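\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DMgm}{\mathrm{DM}_{\mathrm{gm}}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}

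\begin{document}

\title[Finite-dimensionality of open varieties]{Finite-dimensionality of open varieties and the conjectures on algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Kimura-O'Sullivan finiteness for smooth affine cubic hypersurfaces over $\Q$ implies the conservativity conjecture, Voevodsky's nilpotence conjecture, and the standard conjectures over $\C$. It also implies the vanishing of all Albanese kernels over $\Qb$, and the Bass-Tate conjecture in characteristic zero. The hypothesis is shown to be equivalent to an explicit part of Beilinson's conjectures on mixed motives.
\end{abstract}

\maketitle

\section{Introduction}

\noindent All ground fields in this paper are subfields of $\C$.

\subsection{Statement of the main theorem}
Let $\DMgm(k)$ be Voevodsky's category of geometric motives over $k$ with rational coefficients. A motive $M$ is \emph{even} if $\Lambda^nM=0$ for some $n$, and \emph{odd} if $\mathrm{Sym}^nM=0$ for some $n$. It is \emph{finite-dimensional} if it is the direct sum of an even motive and an odd one.

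\begin{conj}[Kimura \cite{Kim05}, O'Sullivan]\label{conj:KO}
The motive of a smooth projective variety is finite-dimensional.
\end{conj}

For a complex surface with $p_g=0$, this is equivalent to the Bloch conjecture \cite{GP03}. Among open varieties, curves have finite-dimensional motives \cite{Gul06,Maz04}. Yin and Zhu treated surfaces without logarithmic two-forms. Write $T(U)$ for the kernel of the Albanese map $h_0(U)^0\to\Alb(U)$ on Suslin homology.

\begin{thm}[Yin-Zhu {\cite[Th.~2.3, Cor.~3.1]{YZ}}]\label{thm:YZ}
Let $U$ be a smooth complex surface with $p_g(U)=0$ whose smooth compactification satisfies the Bloch conjecture. Then $T(U)=0$, and $M(U)$ is finite-dimensional.
\end{thm}

A proof of the Bloch conjecture for $p_g=0$ has recently been given in \cite{OAI26}; we do not use it. The general statement behind Theorem \ref{thm:YZ} is the conservativity conjecture \cite{Ayo17}, which asserts that a motive with zero Betti realization is zero. It remains open.

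Finite-dimensionality is seldom considered for arbitrary open varieties, because O'Sullivan found a smooth complex surface for which it fails \cite[Th.~5.18]{Maz04}. His example, however, rests on a nonzero element of an Albanese kernel, and over $\Qb$ no such element is expected to exist \cite{Bei87}. This suggests the following.

\begin{conj}[Log finiteness conjecture]\label{conj:log}
The motive of a smooth variety over $\Qb$ is finite-dimensional.
\end{conj}

Our main result is that a special case of Conjecture \ref{conj:log} implies conservativity, along with several other central conjectures on cycles.

\begin{thm}\label{thm:1}
Assume that $M(V)\in\DMgm(\Qb)$ is finite-dimensional for every smooth affine cubic hypersurface $V$ defined over $\Q$. Then Conjecture \ref{conj:log} holds. Moreover, over $\C$:
\begin{enumerate}
\item[(a)] every morphism in $\DMgm(\C)$ with zero Betti realization is $\otimes$-nilpotent, and the conservativity conjecture holds;
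\item[(b)] every numerically trivial cycle on a smooth projective variety is smash-nilpotent, and the standard conjectures and Conjecture \ref{conj:KO} hold.
\end{enumerate}
Over $\Qb$:
\begin{enumerate}
\item[(c)] $T(U)=0$ for every smooth connected quasiprojective variety $U$;
\item[(d)] the exterior product of two homologically trivial cycles on smooth projective varieties is zero in the rational Chow group;
\item[(e)] for $U$ smooth and affine, the motivic cohomology $H^j_{\cM}(U,\Q(n))$ vanishes for all $n$ and all $j\ge\dim U+2$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:1} is an implication between open problems. We do not prove its hypothesis, and hence we do not prove conservativity. We do show in Theorem \ref{thm:2} that the hypothesis is equivalent to an explicit part of Beilinson's conjectures, so it is expected to be true.

The classical implications start from stronger-looking assumptions. Voevodsky's nilpotence conjecture \cite{Voe95} implies Conjecture \ref{conj:KO} \cite[Ch.~12]{And04}, and a motivic $t$-structure implies the standard conjectures in characteristic zero \cite{Bei12}. Over finite fields, Kahn \cite{Kah03} derives the vanishing of cycle groups from finite-dimensionality and the Tate conjecture, by means of the Frobenius. In characteristic zero, finite-dimensionality of projective varieties usually gives nilpotence rather than vanishing. Abelian surfaces are finite-dimensional, for example, yet (c) is open for them.

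\subsection{Applications of Theorem \ref{thm:1}}
The first consequence is arithmetic. Milnor $K$-theory of a function field is the colimit of the groups $H^n_{\cM}(U,\Q(n))$ over its smooth affine models, and these groups inject after extension of scalars to $\Qb$. Part (e) therefore gives the statement proposed by Bass and Tate \cite{BT73}.

\begin{cor}
Under the hypothesis of Theorem \ref{thm:1}, if $F$ has transcendence degree $d$ over $\Q$, then $K_n^M(F)$ is torsion for $n\ge d+2$. \qed
\end{cor}

The second is Hodge-theoretic. Hodge classes on abelian varieties are motivated \cite{And96}, and motivated classes are algebraic under the standard conjectures.

\begin{cor}
The hypothesis of Theorem \ref{thm:1} implies the Hodge conjecture for all complex abelian varieties. \qed
\end{cor}

The third produces an abelian category of mixed motives inside Voevodsky's category.

\begin{cor}\label{cor:tan}
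Under the hypothesis of Theorem \ref{thm:1}, the objects of $\DMgm(\Qb)$ whose Betti homology is concentrated in degree zero form a Tannakian category, with the Betti realization as fiber functor.
\end{cor}

Finally, Conjecture \ref{conj:log} cannot be extended to any larger field.

\begin{prop}\label{prop:sharp}
If $k$ is not algebraic over $\Q$, there is a smooth affine cubic hypersurface over $k$ whose motive is not finite-dimensional.
\end{prop}

\subsection{Ideas of the proof}
Call a morphism of motives a \emph{ghost} if its Betti realization is zero. The first idea, which underlies O'Sullivan's example, is that a nonzero ghost between even motives should have a cone which is not finite-dimensional. We use it in reverse. If all cones are finite-dimensional, then ghosts exchange parity, so the composite of two ghosts is zero. The same cones, read in the category of numerical motives, show that homological and numerical equivalence agree.

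The second ingredient is geometric and unconditional: up to twist and shift, every motive is a summand of the motive of a smooth affine cubic hypersurface (Theorem \ref{thm:real}). This lets the hypothesis reach all cones. Combined with the Lefschetz theorem for affine varieties, it also writes every class in (c) and (e) as a composite of two ghosts.

The last step uses linear sections as skeleta, in the manner of Nori, and is akin to Ayoub's connectivity theorem for the motivic Hopf algebra \cite{Ayo14}. A different reduction to hypersurfaces, for Schur finiteness, is due to Ayoub \cite{Ayo07}. The varieties $uv=s$ in Lemma \ref{lem:susp} are the suspensions of Kaliman-Zaidenberg \cite{KZ99}.

\subsection{Notation}
We use covariant motives. The unit is $\Q$, the dual of $M$ is $M^\vee$, and $h_0(M)=\Hom(\Q,M)$. For a closed subscheme $D\subset X$ we put $M(X,D)=\cone(M(D)\to M(X))$. The Betti realization is denoted by $R\colon\DMgm(k)\to D^b(\Q)$, and the \emph{homology} of $M$ is $H_i(M)=H_i(R(M))$. A \emph{Chow motive} is a summand of a finite sum of objects $M(X)(r)[2r]$ with $X$ smooth projective. It is \emph{of degree $i$} if its homology vanishes in all degrees other than $i$. Colimits of motives are homotopy colimits.

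\section{Preliminaries}

\noindent The group $T(U)$ is torsion-free \cite{SS03}. We may therefore take all cycle groups and all (co)homology with rational coefficients.

\subsection{Mixed motives and finite-dimensionality}
We use the following known results.

\begin{enumerate}
\item[(M1)] Motives of possibly singular schemes satisfy $\A^1$-invariance and descent for closed covers and abstract blow-ups. Chow motives embed fully into $\DMgm(k)$ and generate it as a thick subcategory \cite{Voe00}.

\item[(M2)] The big category $\DM^{\mathrm{eff}}(k)$ is a localization of the category of presheaves of rational spectra on smooth affine $k$-schemes; that is, transfers are unnecessary \cite[App.~B]{Ayo14}. Effective geometric motives are compact in it.

\item[(M3)] Constructible motives over a base have the six operations and satisfy continuity \cite{CD19}. The Betti realization commutes with the six operations \cite{Ayo10}.

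\item[(M4)] Bondarko's weight complex functor \cite{Bon10}, from $\DMgm(k)$ to the bounded homotopy category of Chow motives, is exact, is the identity on Chow motives, and is symmetric monoidal \cite{Aok20}.

\item[(M5)] A summand of a finite-dimensional object is finite-dimensional. An even or odd object of Euler characteristic zero is zero \cite[Sect.~9.1]{AK02}, \cite{Kim05}.
\end{enumerate}

An even motive has homology only in even degrees, and an odd motive only in odd degrees. Twists preserve parity and the shift reverses it.

The following theorem identifies the content of Conjecture \ref{conj:log}.

\begin{thm}\label{thm:2}
Over $\Qb$, the following conditions are equivalent.
\begin{enumerate}
\item $M(V)$ is finite-dimensional for every smooth affine cubic hypersurface $V$ defined over $\Q$.
\item Every object of $\DMgm(\Qb)$ is finite-dimensional.
\item Homological and numerical equivalence agree. Every Chow motive is a direct sum of Chow motives each of a single degree. If $P$ is a Chow motive of degree $i$ and $j\equiv i \pmod 2$, then
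\[
\Hom\big(P,\Q(n)[j]\big)=0\quad\text{unless } i=j=2n,
\]
and in that case $R$ is injective on this group.
\end{enumerate}
\end{thm}

In Beilinson's picture \cite{Bei87}, the displayed group is an $\mathrm{Ext}^{j-i}$ in an abelian category of mixed motives, which over $\Qb$ has cohomological dimension one. Condition (3) thus asks for the part of that picture in which $j-i$ is even.

\subsection{Realization by cubic hypersurfaces}
The rest of this section is unconditional.

\begin{thm}\label{thm:real}
Every $M\in\DMgm(k)$ is a direct summand of $M(V)(a)[b]$, for some integers $a,b$ and some smooth affine cubic hypersurface $V$ over $k$. If $k=\Qb$, one can choose $V$ defined over $\Q$.
\end{thm}

We first realize $M$ by a singular scheme.

\begin{lem}\label{lem:sing}
Up to twist and shift, $M$ is a summand of $M(Z)$ for a reduced affine scheme $Z$ of finite type over $k$.
\end{lem}

\begin{proof}
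After a twist, $M$ is effective. Write $M=L(F)$, where $L$ is the localization functor in (M2) and $F$ is a presheaf of rational spectra. We have
\[
F\simeq\colim_m\ \widetilde{\Q}\big[\Omega^\infty (F[m])\big][-m],
\]
where $\widetilde{\Q}[-]$ denotes reduced rational chains. Since $M$ is compact, a shift of $M$ is a summand of $L(\Q[K])$ for some presheaf of spaces $K$.

The presheaf $K$ is a colimit of representable presheaves. The indexing $\infty$-category receives a cofinal map from a partially ordered set \cite[Sect.~4.2.3]{Lur09}, which is the filtered union of its finite subsets. By compactness again, a shift of $M$ is a summand of
\[
\colim_{p\in I}M(X_p),
\]
where $I$ is a finite partially ordered set and $(X_p,\varphi_{pq}\colon X_p\to X_q)_{p\le q}$ is a diagram of smooth affine schemes. It remains to realize this colimit.

Embed each $X_p$ as a closed subscheme of an affine space $V_p$, and put
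\[
G_p=\Big\{v\in\prod_{q\in I}V_q\ :\ v_p\in X_p,\ v_q=\varphi_{pq}(v_p)\text{ for all }q\ge p\Big\}.
\]
Then $G_r\subset G_p$ for $r\le p$. The projections $G_p\to X_p$ are trivial affine bundles and are natural in $p$. For a nonempty chain $\sigma\subset I$, let $\Delta^\sigma\subset\A^I$ be defined by $\sum t_q=1$ and $t_q=0$ for $q\notin\sigma$. For a downward closed subset $J\subset I$, define the reduced closed subscheme
\[
Z_J=\bigcup_{\sigma\subset J}\Delta^\sigma\times G_{\min\sigma}\ \subset\ \A^I\times\prod_qV_q.
\]
If $\tau\subset\sigma$ then $G_{\min\sigma}\subset G_{\min\tau}$. Hence $Z_J$ consists of the points $(t,v)\in Z_I$ such that $t$ is supported in $J$. In particular, $J\mapsto Z_J$ preserves unions and intersections.

Put $Y_p=Z_{I_{\le p}}$. The projection $Y_p\to G_p$ has the section $v\mapsto(e_p,v)$, where $e_p$ is the $p$-th basis vector. The homotopy
\[
(t,v)\longmapsto\big(st+(1-s)e_p,\ v\big),\qquad s\in\A^1,
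\]
stays in $Y_p$, because adding $p$ to a chain in $I_{\le p}$ does not change its minimum. Thus $M(Y_p)\simeq M(X_p)$, naturally in $p$.

Finally, $\colim_{p\in J}M(Y_p)\to M(Z_J)$ is an isomorphism by induction on $\#J$. This is clear if $J$ is empty or has a greatest element. Otherwise choose $p\in J$ maximal. Then $J$ is the union of $J\setminus\{p\}$ and $I_{\le p}$, which meet in $I_{<p}$. Both sides send this square to a pushout, the right side by (M1). We take $Z=Z_I$.
\end{proof}

Next we remove a boundary divisor at the price of a twist.

\begin{lem}\label{lem:susp}
Let $X$ be a smooth quasiprojective variety and $D=D_1\cup\dots\cup D_m$ a normal crossing union of smooth divisors. Then $M(X,D)(m)[m]$ is a summand of $M(U)$ for a smooth quasiprojective variety $U$.
\end{lem}

\begin{proof}
Assume $m\ge1$. Let $B$ be the blow-up of $X\times\PP^1$ along $D_1\times\{0\}$, with projection $b\colon B\to X$ and exceptional divisor $E$. The strict transforms $\Sigma_0,\Sigma_\infty$ of $X\times\{0\}$ and $X\times\{\infty\}$ are disjoint sections, and $b$ is smooth along them. Let $\pi\colon X'\to X$ be their complement. If $s$ is a local equation of $D_1$, then $X'$ is locally given by $uv=s$ in $X\times\A^2$. So $X'$ is smooth, and $D'=\pi^{-1}(D_2\cup\dots\cup D_m)$ is a normal crossing union of $m-1$ smooth divisors.

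For a motive $F$ over $X$, localization and relative purity along the two sections give a distinguished triangle
\begin{equation}\label{eq:sections}
F(-1)[-2]^{\oplus2}\to b_*b^*F\to\pi_*\pi^*F\to F(-1)[-1]^{\oplus2}.
\end{equation}
The first two terms satisfy the projection formula, so $\pi_*\pi^*F\simeq F\otimes\pi_*\Q$.

Let $\iota\colon D_1\to X$ and $j_1\colon X\setminus D_1\to X$ be the inclusions. The blow-up formula reads
\[
b_*\Q\simeq\Q\oplus\Q(-1)[-2]\oplus\iota_*\Q(-1)[-2],
\]
where the last two summands are the Gysin images of $\Sigma_\infty$ and $E$. Since $[\Sigma_0]=[\Sigma_\infty]-[E]$, the triangle \eqref{eq:sections} gives
\[
\pi_*\Q\simeq\Q\oplus\cone(\Q\to\iota_*\Q)(-1)[-2]\simeq\Q\oplus j_{1!}\Q(-1)[-1].
\]

Now let $F$ be the extension by zero of $\Q$ from $X\setminus(D_2\cup\dots\cup D_m)$. The direct images of $\pi^*F$ and $F\otimes j_{1!}\Q$ on $\Spec k$ are $M(X',D')^\vee$ and $M(X,D)^\vee$. Hence $M(X,D)(1)[1]$ is a summand of $M(X',D')$. The lemma follows by induction on $m$.
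\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Take $Z$ as in Lemma \ref{lem:sing}, and embed $Z_+=Z\sqcup\Spec k$ as a proper closed subscheme of some $\A^N$. Let $X\to\A^N$ be a log resolution which is an isomorphism outside $Z_+$, and let $D$ be the preimage of $Z_+$. By (M1),
\[
M(X,D)\simeq M(\A^N,Z_+)\simeq M(Z)[1].
\]
By Lemma \ref{lem:susp} and Jouanolou's device \cite{Jou73}, we may therefore assume that $M=M(W)$, with $W$ smooth, affine and equidimensional. If $k=\Qb$, choose a model of $W$ over a number field and regard it as a $\Q$-scheme. Its base change to $\Qb$ contains $W$ as an open and closed subscheme, so we may assume that $W$ is defined over $\Q$.

Adding variables for monomials, we embed $W$ in some $\A^n$, in codimension $c>0$, with equations $f_1,\dots,f_r$ of maximal degree two. Let
\[
V=\Big\{\sum_iy_if_i(x)=1\Big\}\subset\A^{n+r}.
\]
This is an affine bundle over $\A^n\setminus W$, so it is smooth. The Gysin triangle gives $M(V)\simeq\Q\oplus M(W)(c)[2c-1]$.
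\end{proof}

\subsection{Composites of two ghosts}

\begin{prop}\label{prop:two}
Let $N\in\DMgm(\Qb)$ satisfy $H_i(N)=0$ for $i\le1$. Then every morphism $z\colon\Q\to N$ is a composite of two ghosts.
\end{prop}

\begin{proof}
Complete $z$ to a distinguished triangle $M\to\Q\to N\to M[1]$. Then $H_0(M)\to\Q$ is surjective. By Theorem \ref{thm:real} there is a split epimorphism $M(V)(a)[-r]\to M$ with $V$ smooth, affine and connected. In particular $H_r(V)\ne0$, so $0\le r\le\dim V$.

Let $V_r\subset V$ be a general linear section of dimension $r$. The Lefschetz theorem for smooth quasiprojective varieties \cite[Part~II]{GM88} says that $H_r(V_r)\to H_r(V)$ is surjective. Since $V_r$ is affine, its homology vanishes above degree $r$. So $P=M(V_r)(a)[-r]$ has no homology in positive degrees, and the composite $g\colon P\to M\to\Q$ is surjective on $H_0$.

As $z\circ g=0$, the morphism $z$ factors as
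\[
\Q\to\cone(g)\to N.
\]
The first arrow is a ghost because $H_0(g)$ is surjective. The second is a ghost because $\cone(g)$ has homology only in degrees $\le1$, and $N$ only in degrees $\ge2$.
\end{proof}

\section{Proof of the main theorem}

\noindent We first prove Theorem \ref{thm:2} and then deduce Theorem \ref{thm:1}. The ground field is $\Qb$ unless stated otherwise.

\subsection{Proof of (1) \texorpdfstring{$\Rightarrow$}{=>} (2) \texorpdfstring{$\Rightarrow$}{=>} (3)}\label{ss:123}
The first implication follows from Theorem \ref{thm:real} and (M5). Now assume (2), and write $M=M_+\oplus M_-$ for a decomposition into an even and an odd part.

\begin{lem}\label{lem:key}
Under condition (2):
\begin{enumerate}
\item[(i)] $R$ is conservative, and a motive whose homology lies in even degrees is even;
\item[(ii)] a ghost between two even motives, or between two odd motives, is zero;
\item[(iii)] the composite and the tensor product of two ghosts are zero.
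\end{enumerate}
\end{lem}

\begin{proof}
If $M$ has no odd homology, then $R(M_-)=0$, so $M_-=0$ by (M5). Likewise $M_+=0$ if $M$ has no even homology. This proves (i).

For (ii), after a shift we may assume that $f\colon A\to B$ is a ghost between even motives. Its cone $C$ satisfies $R(C)\simeq R(B)\oplus R(A)[1]$. The composite
\[
B\to C\to C_+
\]
is therefore an isomorphism on homology, and hence an isomorphism by (i). So $B\to C$ is a split monomorphism, which forces $f=0$.

By (ii), a ghost maps even parts to odd parts and odd parts to even parts. The composite of two ghosts is then a ghost which preserves parity, so it is zero. Finally, $f\otimes g=(f\otimes1)\circ(1\otimes g)$.
\end{proof}

We now compare homological and numerical equivalence. View a cycle as a morphism $z\colon\Q\to P$ with $P$ a Chow motive. Suppose that $z$ is numerically trivial and $R(z)\neq0$. After composing with the projection to $P_+$, we may assume that $P$ is even. Since $R(z)$ is injective on homology, $C=\cone(z)$ has homology in even degrees. By Lemma \ref{lem:key}, $\Lambda^nC=0$ for some $n$.

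Apply the functor (M4), and pass to complexes of numerical motives. The morphism $z$ becomes zero, so $C$ becomes $P\oplus\Q[1]$. The $n$-th exterior power of this object contains $\Lambda^n(\Q[1])=\Q[n]\ne0$ as a summand. This contradiction shows that the two equivalences agree.

In characteristic zero, this equality for all varieties implies all the standard conjectures \cite{Kle68}. In particular, for a Chow motive $P$, the projectors onto the groups $H_i(P)$ come from endomorphisms of $P$. Ghost endomorphisms form an ideal of square zero, so these projectors lift to a complete system of orthogonal idempotents. This gives the decomposition required in (3).

Lastly, let $P$ be of degree $i$ and let $j\equiv i\pmod2$. Then $P$ and $\Q(n)[j]$ have the same parity, so $R$ is injective on $\Hom(P,\Q(n)[j])$ by Lemma \ref{lem:key}. The image is zero for $j\ne i$. For $j=i$ it consists of morphisms of Hodge structures $H_i(P)\to\Q(n)$, which vanish unless $i=2n$. \qed

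\subsection{Proof of (3) \texorpdfstring{$\Rightarrow$}{=>} (2) \texorpdfstring{$\Rightarrow$}{=>} (1)}\label{ss:321}
The second implication is trivial. Assume (3). Let $\cP$ be the category of finite sums of objects $P[m]$, where $P$ is a Chow motive of some degree $i$ and $m\equiv i\pmod 2$. For two such objects we have
\[
\Hom\big(P[m],P'[m']\big)=\Hom\big(P\otimes P'^\vee,\Q[m'-m]\big).
\]
By (3), this group vanishes unless $m=m'$ and $i=i'$. In that case it equals the group of morphisms of numerical motives. Thus $R$ is faithful on $\cP$, and $\cP$ is semisimple by Jannsen's theorem \cite{Jan92}. Below, $S$ and $S'$ denote simple objects of $\cP$.

Let $\cE$ be the class of finite successive extensions of simple objects of $\cP$. It is stable under $[\pm2]$ and under tensor products, and its objects have homology in even degrees.

\medskip
\noindent\emph{Step 1. If $E\in\cE$ and $f\colon S\to E$ is nonzero, then $\cone(f)\in\cE$.}

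Take a triangle $E'\to E\to S'\to E'[1]$ with $E'\in\cE$ of smaller length. If $S\to S'$ is nonzero, it is an isomorphism, and $\cone(f)\simeq E'$. Otherwise $f$ lifts to a nonzero morphism $f'\colon S\to E'$. Then $\cone(f)$ is an extension of $S'$ by $\cone(f')$, and we conclude by induction.

\medskip
\noindent\emph{Step 2. A ghost $g\colon E\to F$ between objects of $\cE$ is zero.}

Take a triangle $S\to E\to E''\to S[1]$ with $E''\in\cE$ of smaller length. The composite $S\to F$ is a ghost, so its cone has nonzero odd homology. By Step 1 this composite is zero. Hence $g$ factors through a morphism $E''\to F$. The latter is a ghost, because $E\to E''$ is surjective on homology. It vanishes by induction.

For $E\in\cE$ and $n>\dim H_*(E)$, the antisymmetrizer of $E^{\otimes n}$ is a ghost. Step 2 therefore shows that every object of $\cE$ is even.

\medskip
\noindent\emph{Step 3. Let $\cD$ be the class of objects $E\oplus F[1]$ with $E,F\in\cE$. Then the cone of any morphism $f=(f_0,f_1)\colon S\to E\oplus F[1]$ lies in $\cD$.}

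If $f_0=0$, the cone is $E\oplus\cone(f_1)$, and $\cone(f_1)[-1]$ is an extension of $S$ by $F$. If $f_0\neq0$, then $\cone(f_0)\in\cE$ by Step 1, and there is a triangle
\[
F[1]\to\cone(f)\to\cone(f_0)\xrightarrow{\ \partial\ }F[2].
\]
The morphism $\partial$ factors through $S[1]$, which has only odd homology. So $\partial$ is a ghost between objects of $\cE$. It is zero by Step 2, and the triangle splits.

\medskip
The class $\cD$ is stable under shifts. By Step 3 it contains every successive extension of shifts of simple objects of $\cP$. By (3) and (M1), every motive is a summand of such an extension. The objects of $\cD$ are finite-dimensional, so (M5) gives (2). Theorem \ref{thm:2} is proved. \qed

\subsection{Proof of Theorem \ref{thm:1}}
By Theorem \ref{thm:2}, every motive over $\Qb$ is finite-dimensional. In particular Conjecture \ref{conj:log} holds. Lemma \ref{lem:key} gives (d), and together with Proposition \ref{prop:two} it gives
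\begin{equation}\label{eq:van}
h_0(N)=0\quad\text{whenever }H_i(N)=0\text{ for all }i\le1.
\end{equation}

For (e), apply \eqref{eq:van} to $N=M(U)^\vee(n)[j]$. Since $U$ is affine, the homology of $N$ lies in degrees $\ge j-\dim U\ge2$.

For (c), we argue as in \cite{YZ}, using the motivic form of the Albanese map. Let $G=\Alb(U)$. The sheaf $G\otimes\Q$ is a summand of $M(G)$, with homology $H_1(G)$ in degree one \cite{AEH15}. A base point of $U$ gives a morphism
\[
M(U)\to\Q\oplus(G\otimes\Q),
\]
which induces the degree and the Albanese map on $h_0$, and isomorphisms on $H_0$ and $H_1$. Its fiber $N$ has homology in degrees $\ge2$, and $h_0(N)$ surjects onto $T(U)$. Hence $T(U)=0$ by \eqref{eq:van}.

For (a), by duality it suffices to consider a ghost $f\colon\Q\to M$ in $\DMgm(\C)$. By continuity, $f$ is the pullback of a morphism $f_S\colon\Q\to M_S$ along some $\Spec\C\to S$. Here $\pi\colon S\to\Spec\Qb$ is smooth and connected, and $M_S$ is dualizable. The realization of $M_S$ has locally constant cohomology sheaves. The class
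\[
R(f_S)\in H^0\big(S(\C),R(M_S)\big)
\]
vanishes at one point, and hence on every contractible open subset. Since $S(\C)$ is covered by finitely many such subsets, say $n$, its $n$-th cup power is zero. By (M3), the morphism
\[
g\colon\Q\to\pi_*(M_S^{\otimes n})
\]
adjoint to $f_S^{\otimes n}$ is therefore a ghost over $\Qb$. Lemma \ref{lem:key} gives $g\otimes g=0$. As $f_S^{\otimes n}$ factors through $\pi^*g$, we obtain $f^{\otimes2n}=0$.

If $R(M)=0$, the identity of $M$ is a ghost, so some tensor power of $M$ vanishes. Since $M$ is a summand of $M\otimes M^\vee\otimes M$, this forces $M=0$. Applying this to cones proves conservativity.

For (b), we first show that homological and numerical equivalence agree over $\C$. Let $z$ be a cycle with nonzero cohomology class on a smooth projective complex variety $X$. Spread out $(X,z)$ to a smooth projective family $\cX\to S$ over a smooth connected $\Qb$-variety. Choose a smooth projective compactification $\overline{\cX}$, a point $s\in S(\Qb)$, and let $\iota\colon\cX_s\to\overline{\cX}$ be the inclusion.

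The class $[z_s]$ is nonzero and invariant under monodromy. By Deligne's theorems \cite[Sect.~4]{Del71}, the monodromy is semisimple, and every invariant class extends to $\overline{\cX}$. Semisimplicity implies that $[z_s]$ pairs nontrivially with some invariant class. Hence $\iota_*[z_s]\neq0$. By \S\ref{ss:123}, there is a cycle $w$ on $\overline{\cX}$ with $w\cdot\iota_*z_s\ne0$. Intersection numbers are constant in the family, so $w|_X\cdot z\neq0$.

A numerically trivial cycle is thus a ghost, and it is smash-nilpotent by (a). The standard conjectures follow from \cite{Kle68}, and Conjecture \ref{conj:KO} follows from \cite[Ch.~12]{And04}. \qed

\begin{proof}[Proof of Corollary \ref{cor:tan}]
Let $\cM$ be the category in question. It is a rigid tensor category, and $R$ is faithful and conservative on it by Lemma \ref{lem:key}. Let $f\colon A\to B$ be a morphism in $\cM$. Its cone has homology in degrees $0$ and $1$, so its decomposition by parity reads
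\[
\cone(f)=C\oplus K[1],\qquad C,K\in\cM.
\]
We claim that $K\to A$ is a kernel of $f$. A morphism $A'\to A$ in $\cM$ which is killed by $f$ lifts to $C[-1]\oplus K$. The component $A'\to C[-1]\to A$ is a composite of two ghosts, so it is zero. Thus $A'\to A$ factors through $K$, and the factorization is unique because $R$ is faithful.

Dually, $B\to C$ is a cokernel. The functor $R$ preserves these kernels and cokernels. Since it is conservative, the morphism from the coimage of $f$ to its image is an isomorphism. Hence $\cM$ is abelian and $R$ is a fiber functor.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $t\in k$ be transcendental. The symbol $\{2,t\}$ is nonzero in $K_2(\Q(t))\otimes\Q$, as its tame symbol at $t=0$ shows. It remains nonzero over $k$, by transfer and specialization. It therefore defines a nonzero ghost $\Q\to\Q(2)[2]$.

Suppose that its cone $C$ is finite-dimensional. The morphism $\Q(2)[2]\to C_+$ is then an isomorphism on homology. It is an isomorphism, because $R$ is conservative on motives of abelian type \cite{Wil15}. This forces $\{2,t\}=0$, a contradiction. So $C$ is not finite-dimensional, and we conclude by Theorem \ref{thm:real} and (M5).
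\end{proof}

\subsection{Chow-K\"unneth decompositions and the \texorpdfstring{$t$}{t}-structure}
Yin and Zhu obtain finite-dimensionality from a finer splitting. Say that $M$ has a \emph{Chow-K\"unneth decomposition} if $M\simeq\bigoplus_iM_i[i]$, where each $M_i$ is even and has homology only in degree zero. We end by showing what this stronger property amounts to.

\begin{cor}\label{cor:t}
Over $\Qb$, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] $M(V)$ has a Chow-K\"unneth decomposition for every smooth affine cubic hypersurface $V$ defined over $\Q$.
\item[(ii)] The functor $R$ is conservative, and $\DMgm(\Qb)$ has a bounded $t$-structure for which $R$ is $t$-exact and $\Hom(A,B[m])=0$ for $A,B$ in the heart and $m\ge2$.
\item[(iii)] Conjecture \ref{conj:log} holds, and $\Hom(P,\Q(n)[j])=0$ whenever $P$ is a Chow motive of degree $i$ and $j-i$ is odd and negative.
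\end{enumerate}
\end{cor}

\begin{proof}
Under Conjecture \ref{conj:log}, Chow-K\"unneth decompositions pass to summands. Indeed, the projectors onto the homology groups of a summand come from endomorphisms, and they lift to orthogonal idempotents as in \S\ref{ss:123}.

Assume (i). By Theorems \ref{thm:2} and \ref{thm:real}, $R$ is conservative and every motive has a Chow-K\"unneth decomposition. Let $f\colon A\to B[m]$ with $A,B\in\cM$ and $m\ne0,1$, and let $C=\cone(f)$. The composite $B[m]\to C\to C_m[m]$ is an isomorphism on homology, so $f=0$. The motives with homology in degrees $\ge0$ and those with homology in degrees $\le0$ therefore define a $t$-structure as in (ii).

Assume (ii). Every object is then the sum of its shifted homology objects, and the objects of the heart are even by conservativity. This gives Conjecture \ref{conj:log}. The vanishing in (iii) is the orthogonality axiom of the $t$-structure.

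Assume (iii), and use the notation of \S\ref{ss:321}. If $S$ and $S'$ have homology in different degrees, then $\Hom(S,S'[1])=0$. This follows from \eqref{eq:van} when the degree of $S'$ is the larger one, and from (iii) otherwise. By induction on the length, every object of $\cE$ is a direct sum of pieces, each built from simple objects of a single degree. So the objects of $\cD$ have Chow-K\"unneth decompositions, and so do their summands.
\end{proof}

We do not know whether Conjecture \ref{conj:log} alone implies the vanishing in odd negative degrees in (iii). By Corollary \ref{cor:t}, this is all that separates it from the motivic $t$-structure over $\Qb$.

\end{document}
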